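\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\nm}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}

\title{Observability inequality for waves on subanalytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wave equation, geometric control, defect measures, subanalytic sets, singular domains}
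\subjclass[2020]{35L05, 93B07, 35A27, 32B20}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded subanalytic domain, whose boundary may have arbitrary singularities. We prove that the high frequency energy of Dirichlet waves in $\Omega$ travels at unit speed along generalized rays. We deduce that the geometric control theorem of Bardos, Lebeau and Rauch holds on $\Omega$: if every ray of length $T_0$ meets an open set $\omega$, then waves are observable from $\omega$ in any time $T>T_0$.
\end{abstract}
\maketitle

\section{Introduction}
Waves of high frequency carry their energy along the rays of geometrical optics. A well-known consequence of this principle is the theorem of Bardos, Lebeau and Rauch \cite{blr}. Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary, and consider the real solutions of
\begin{equation}\label{wave}
\pa_t^2\phi=\Delta\phi,\qquad (\phi,\pa_t\phi)\in C\big(\R;H^1_0(\Omega)\times L^2(\Omega)\big).
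\end{equation}
If every ray of length $T_0$ meets an open set $\omega$, then for each $T>T_0$ there is a constant $C$ such that
\begin{equation}\label{obs}
E(\phi):=\int_\Omega|\pa_t\phi|^2+|\nabla\phi|^2\le C\int_0^T\!\!\int_\omega|\pa_t\phi|^2 .
\end{equation}
This is called the observability inequality. It is equivalent to exact controllability from $\omega$ in time $T$ \cite{li}, and it implies that a damping on $\omega$ makes the energy decay exponentially \cite{ha}.

The original proof rests on the propagation theorem of Melrose and Sj\"ostrand \cite{ms}, and it is a natural problem to decide what survives when the boundary is not smooth. Defect measures have given propagation results on convex $C^{1,1}$ domains \cite{gl}, and the control theorem on $C^3$ and then $C^2$ domains \cite{bu,bdl}. For singular boundaries, propagation of analytic singularities was proved by Lebeau \cite{le} on analytic domains with corners, in a broad sense which allows suitably stratified boundaries. Vasy \cite{va} obtained the $C^\infty$ and Sobolev version on manifolds with corners, and cones and edges are treated in \cite{mw,mvw}. Each of these works restricts the type of the singularities. As far as we know, no propagation theorem covers all semi-algebraic domains, where faces may be tangent to any order and cuspidal edges and horns may run into one another.

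We prove here the propagation of energy (Theorem \ref{thm_prop}) and the geometric control theorem (Theorem \ref{thm_obs}) on every bounded subanalytic domain, in every dimension. The rays are defined by a variational condition which involves no choice of stratification. The main point is to show that waves cannot linger near the singularities. We get this from a multiplier inequality in the spirit of Morawetz \cite{mo}. The multiplier is a log-Lipschitz vector field, tangent to all the strata of the boundary, whose derivative is logarithmically large and positive in the directions normal to each stratum. Vector fields with positive derivative adapted to an analytic singularity go back to the work of Palamodov \cite{pal} on the converse of the Lagrange--Dirichlet theorem. Lipschitz selections and a logarithmic construction are also used in the recent preprint \cite{ld} on that problem.

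Section \ref{sec_sub} defines the rays and collects the geometric results that we quote. Section \ref{sec_mor} constructs the multiplier and proves the Morawetz inequality. In Section \ref{sec_obs} we derive a transport equation for defect measures, and then state and prove the two main theorems.

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is nonempty, open, bounded and subanalytic. After a dilation, $\Ob$ lies in the interior of a closed ball $\BB$ of diameter $1$. Functions on $\Omega$ are extended by zero. We write $|\cdot|$ for the Euclidean norm, $a\cdot b=\sum a_ib_i$, $\|\cdot\|$ for the $L^2$ norm, $B(x,r)$ for open balls, and $\av_B$ for the average over $B$. The positive constants $c$ and $C$ may change from line to line.

\section{Subanalytic sets and their rays}\label{sec_sub}
A subset of $\R^n$ is \textbf{subanalytic} if it is locally the projection of a bounded set which is locally described by finitely many analytic equations and inequalities. A map is subanalytic if its graph is. We use the basic theory freely \cite{bm}, in particular Whitney stratifications and the uniform bound for the number of components in a bounded subanalytic family. A subanalytic Lipschitz map $V$ has a one-sided derivative $V'(x;\xi)$ at every point $x$ and in every direction $\xi$. A bounded subanalytic set of dimension at most $k$ is contained in finitely many Lipschitz graphs over $k$-dimensional subspaces \cite{ku,p2}.

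Let $\V$ be the set of compactly supported subanalytic Lipschitz vector fields on $\R^n$ whose flow preserves $\Omega$. It is a vector space, by the product formula for flows applied to the closed set $\R^n\setminus\Omega$. A pair $(x,\xi)$ is \textbf{diffractive} if $\Omega=\{z>0\}$ near $x$, where $z$ is analytic, $z(x)=0$, $\nabla z(x)\ne0$, $\nabla z(x)\cdot\xi=0$ and $D^2z(x)\xi\cdot\xi>0$.

\begin{dfn}\label{dfn_ray}
A \textbf{ray} of length $T$ is a Lipschitz curve $\gamma:[0,T]\to\Ob$ such that:
\begin{enumerate}[(i)]
\item $|\gamma'(t)|=1$ for almost every $t$;
\item $\big(\gamma'\cdot (V\circ\gamma)\big)'=\gamma'\cdot(V\circ\gamma)'$ in the sense of distributions, for every $V\in\V$;
\item for almost every $t$, the pair $(\gamma(t),\gamma'(t))$ is not diffractive.
\end{enumerate}
\end{dfn}

Condition (ii) says that $\gamma$ is stationary for $\int|\gamma'|^2$ under the deformations generated by $\V$. It forces straight motion in $\Omega$, and specular reflection at transversal impacts on the regular part of the boundary. Condition (iii) forbids creeping around a convex obstacle, as in \cite{ms,va}.

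\begin{exa}
On an edge of a polyhedron, a ray keeps the component of its velocity along the edge. At a vertex it may leave in any direction, but by (i) it cannot wait there. In the cusp $\{0<x_1<1,\ |x_2|<x_1^2\}$, the field $V=(x_1,2x_2)$ agrees near the tip with an element of $\V$. There (i) and (ii) give $(\gamma'\cdot V\circ\gamma)'\ge1$, so a ray stays in $B(0,\ep)$ for a time at most $4\ep$. Lemma \ref{lem_field} provides a substitute for this field at an arbitrary singularity.
\end{exa}

We rely on the Lipschitz stratifications of Mostowski \cite{mos}. Their existence for subanalytic sets is due to Parusi\'nski \cite{p2}. The extension property below follows from \cite[Proposition 1.5]{p1} and Kirszbraun's theorem.

\begin{thm}[Lipschitz stratifications]\label{thm_strat}
Let $X\subset\BB$ be a nonempty compact subanalytic set with empty interior, and let $Y_1,\dots,Y_m$ be compact subanalytic subsets of $X$. There are compact subanalytic sets $\emptyset\ne X^0\subset\dots\subset X^{n-1}=X$ and a constant $C$ with the following properties.
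\begin{enumerate}[(i)]
\item Each $S^j:=X^j\setminus X^{j-1}$ (with $X^{-1}=\emptyset$) is empty or an analytic manifold of dimension $j$. Its components are called strata, and each $Y_i$ is a union of strata.
\item Call a vector field \textbf{stratified} if it is tangent to the stratum of $x$ at each $x\in X$ where it is defined. If $j\geq1$ and $X^{j-1}\subset W\subset X^j$, then every stratified $L$-Lipschitz field on $W$ which is bounded by $L$ on $X^0$ extends to a stratified $CL$-Lipschitz field on $\R^n$.
\end{enumerate}
\end{thm}

The flow of a stratified Lipschitz field preserves each stratum, as one sees by induction on $j$. We also need the following theorem of Fefferman and Shvartsman \cite[Theorem 1.1]{fs}.

\begin{thm}[Finiteness principle]\label{thm_fs}
Let $X$ be a metric space and let $F(x)\subset\R^n$, $x\in X$, be nonempty compact convex sets. If $F$ has an $L$-Lipschitz selection on every subset of $X$ with at most $2^n$ points, then it has a $C(n)L$-Lipschitz selection on $X$.
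\end{thm}

\section{Morawetz inequality}\label{sec_mor}
In this section we fix a set $X\supset\pa\Omega$, stratified as in Theorem \ref{thm_strat} so that $\pa\Omega$ is a union of strata. The flows of stratified Lipschitz fields then preserve $\Omega$. Constants may depend on the stratification.

Let $T_x$ be the tangent space at $x$ to its stratum, with $T_x=\R^n$ for $x\notin X$, and let $P_x$ be the orthogonal projection onto $T_x$. Put $\rho_j=\dist(\cdot,X^j)$, $\rho_{-1}=1$ and $\rho=\rho_{n-1}$, so that $\rho_{-1}\ge\rho_0\ge\dots\ge\rho_{n-1}$ on $\BB$. Choose measurably a point $q_j(x)\in X^j$ nearest to $x$, and let $N_j(x)=I-P_{q_j(x)}$. For $x\in\BB$ and $0<d\le1$, set
$$\ell_j(x,d)=\log\frac{\max(\rho_{j-1}(x),d)}{\max(\rho_j(x),d)},\qquad \Lambda(x,d)=\sum_{j=0}^{n-1}\ell_j(x,d)N_j(x).$$
When $x\notin X$ we also allow $d=0$.

We begin with two geometric lemmas. The first says that, away from $X^{j-1}$, the set $X^j$ consists of a bounded number of almost flat parallel sheets.

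\begin{lem}\label{lem_flat}
There are $c,C>0$ such that the following holds for $0\le j<n$, $q\in S^j$ and $r=\rho_{j-1}(q)$.
\begin{enumerate}
\item There are stratified fields $V_v$ on $\R^n$, linear in $v\in T_q$, with $V_v(q)=v$ and $\Lip V_v\le C|v|/r$.
\item We have $|P_z-P_q|\le C|z-q|/r$ for $z\in X^j\cap B(q,cr)$, and the set $F_q:=X^j\cap(q+T_q^\perp)\cap B(q,cr)$ has at most $C$ points.
\item Let $\sigma\le cr$, $z\in X^j$ and $v\in T_q$, with $|z-q|\le\sigma$ and $|v|\le\sigma$. Then the stratum of $z$ contains a point $z'$ such that $P_q(z'-q)=v$ and $|(I-P_q)(z'-z)|\le C\sigma^2/r$.
\item Every $v\in T_q$ is the value at $q$ of an element of $\V$.
\end{enumerate}
\end{lem}
\begin{proof}
The case $j=0$ is trivial, since $X^0$ is finite. For (1), let $v$ run over an orthonormal basis of $T_q$, and extend the field equal to $0$ on $X^{j-1}$ and to $v$ at $q$.

If $z$ is as in (2), then $z\in S^j$, $V_v(z)\in T_z$ and $|V_v(z)-v|\le C|v||z-q|/r$. This gives the estimate. For $c$ small it follows that $T_z\cap T_q^\perp=0$. The sets $F_q$ are therefore discrete, and as they form a subanalytic family their cardinality is bounded.

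For $v'\in T_q$ with $|v'|\le3\sigma$, let $\Phi^{v'}$ be the time one map of $V_{v'}$. If $c$ is small, the trajectory of $z$ stays within $5\sigma$ of $q$, and $|\Phi^{v'}(z)-z-v'|\le C\sigma^2/r\le\sigma$. The continuous map $v'\mapsto v'+v-P_q(\Phi^{v'}(z)-q)$ thus sends the closed ball of radius $3\sigma$ into itself. By Brouwer's theorem it has a fixed point $v'$, and $z'=\Phi^{v'}(z)$ satisfies (3).

For (4), start with $V(x)=\max(0,1-|x-q|/r)\,v$, which vanishes on $X^{j-1}$. Suppose that $V$ is subanalytic, Lipschitz, and stratified on $X^{i-1}$, where $i\geq j$. Write $V=W+Z$, where $W$ is a stratified Lipschitz extension of $V|_{X^{i-1}}$. Since $|Z|\le C\rho_{i-1}$, assertion (2) shows that $P_xZ(x)$ is Lipschitz on $X^i$. Hence so is the subanalytic field $P_xV(x)=W(x)+P_xZ(x)$. Replace $V$ by the coordinatewise McShane extension of this field, which is subanalytic. Do this for $i=j,\dots,n-1$, and then multiply by a subanalytic Lipschitz cut-off equal to $1$ on $\BB$.
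\end{proof}

\begin{lem}\label{lem_field}
There is a bounded stratified field $w$ on $\BB$ such that, for $x\ne y$ in $\BB$ and $d=|x-y|$,
\begin{equation}\label{eq_w}
w(x)-w(y)=\Lambda(x,d)(x-y)+O(d).
\end{equation}
Moreover, $w$ is the uniform limit on $\BB$, as $\delta\to0$, of stratified fields $w_\delta$ such that $\Lip w_\delta\le C\log(1/\delta)$ and $w_\delta=w$ on $\BB\cap\{\rho\ge4\delta\}$.
\end{lem}
In particular $w$ is locally Lipschitz off $X$, with $Dw=\Lambda(\cdot,0)+O(1)$ almost everywhere.

\begin{proof}
\emph{Step 1: a field satisfying \eqref{eq_w}, not yet stratified.} For $0<\sigma\le1$, let $g_\sigma(y)$ be the largest of the numbers $\rho_j(y)^2/2$ with $j\ge0$ and $\rho_j(y)\le\sigma$, or $0$ if there is none. Let $G_\sigma$ be the convolution of $g_\sigma$ with a standard mollifier supported in $B(0,\sigma/2)$. Then $|D^kG_\sigma|\le C\sigma^{2-k}$ for $k\le3$. The field $w^0=\int_0^1\nabla G_\sigma\,d\sigma/\sigma$ is thus bounded. Using Taylor's formula for $\sigma>d$, we get
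$$w^0(x)-w^0(y)=\Big(\int_d^1D^2G_\sigma(x)\frac{d\sigma}\sigma\Big)(x-y)+O(d).$$
We claim that this integral equals $\Lambda(x,d)+O(1)$.

If $\sigma\le\rho(x)/2$, then $D^2G_\sigma(x)=0$. Suppose now that $2\rho_j(x)\le\sigma\le c\rho_{j-1}(x)$, with $c$ small. Then $q=q_j(x)$ lies in $S^j$, $r=\rho_{j-1}(q)\ge\rho_{j-1}(x)/2$, and $g_\sigma=\rho_j^2/2$ on $B(x,\sigma/2)$. Write $N=N_j(x)$ and take $y$ in this ball. Lemma \ref{lem_flat}(3), with $z=q$ and $v=P_q(y-q)$, gives $\rho_j(y)\le|N(y-q)|+C\sigma^2/r$. With $z=q_j(y)$, $v=0$ and $2\sigma$ in place of $\sigma$, it gives a point $p\in F_q$ such that $|p-q|\le3\sigma$ and
$$\rho_j(y)\ge|N(y-q)|-|p-q|-C\sigma^2/r.$$
Comparing $g_\sigma(y)$ with $|N(y-q)|^2/2$, we obtain
$$|D^2G_\sigma(x)-N|\le C\frac\sigma r+C\sum_{p\in F_q,\ |p-q|\le3\sigma}\frac{|p-q|}\sigma .$$
As $F_q$ has bounded cardinality, the right-hand side has bounded integral for $d\sigma/\sigma$ over this range of $\sigma$. The values of $\sigma$ lying in none of the above ranges have bounded measure for $d\sigma/\sigma$. This proves the claim, so $w^0$ satisfies \eqref{eq_w}.

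\emph{Step 2: finite sets.} We show that every $E\subset X$ with at most $2^n$ points carries a stratified field $\xi$ such that
\begin{equation}\label{eq_xi}
|\xi|\le C,\qquad \xi(x)-\xi(y)=\log(1/d)\,(x-y)+O(d),\quad d=|x-y|,
\end{equation}
with constants independent of $E$.

View $E=(x_1,\dots,x_k)$ as a point of a product of strata $A\subset\R^{nk}$. There are finitely many such products. Let $\alpha$ run over the linear forms on $\R^{nk}$ which give the coordinates of the differences $x_i-x_l$. We apply rectilinearization and then transformation to normal crossings \cite[Theorems 0.2 and 4.4]{bm}. This gives finitely many maps $\pi$, analytic near $[-1,1]^{nk}$, such that the images of the open cube cover $A$ and the following holds on the cube. Whether $\pi(s)\in A$ depends only on the signs of the coordinates $s_m$, and each $\alpha\circ\pi$ is either zero or a monomial times a nonvanishing function.

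Write $E=\pi(s)$. Let $v$ have coordinates $s_m\log(1/|s_m|)$, understood as $0$ if $s_m=0$, and set $\xi=D\pi(s)v$. This vector is bounded. It is tangent to $A$, because $s+tv$ has the same signs as $s$ for small $t$. Differentiating the monomials gives
$$\alpha(\xi)=\alpha(E)\log(1/|\alpha(E)|)+O(|\alpha(E)|).$$
Since $a\log(d/a)\le d$ for $0\le a\le d$, this implies \eqref{eq_xi}.

\emph{Step 3: correction of $w^0$.} For $x\in X$ we have $\sum_j\ell_j(x,d)=\log(1/d)$. The field $\zeta=\xi-w^0$ on $E$ therefore satisfies
$$\zeta(x)-\zeta(y)=\sum_jv_j+O(d),\qquad v_j=\ell_j(x,d)\,P_{q_j(x)}(x-y).$$
If $\rho_j(x)\ge\rho_{j-1}(x)/2$, then $v_j=O(d)$. Otherwise, consider the field $V_{v_j}$ given by Lemma \ref{lem_flat}(1) at $q_j(x)$. Since $\ell_j\le\rho_{j-1}/\max(\rho_j,d)$, its Lipschitz constant is at most $Cd/\max(\rho_j(x),d)$. This constant is bounded, and it also gives $V_{v_j}(x)=v_j+O(d)$. Summing over $j$, we get a stratified field $V^{x,y}$ with
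\begin{equation}\label{eq_pair}
\Lip V^{x,y}\le C,\qquad \zeta(x)-\zeta(y)=V^{x,y}(x)+O(|x-y|).
\end{equation}

We claim that for $y\in E'\subset E$ there is a stratified field $\tau$ on $E'$ with $\tau(y)=0$ and $\Lip(\zeta-\tau)\le C$. We argue by induction on the cardinality of $E'$, the case of one point being clear. Split $E'$ into two nonempty parts $E_1\ni y$ and $E_2$ whose distance is at least $2^{-n}$ times the diameter of $E'$. Pick $x\in E_2$, and let $\tau_1$ and $\tau_2$ be the fields associated with $(E_1,y)$ and $(E_2,x)$. Put $\tau=\tau_1$ on $E_1$ and $\tau=\tau_2+V^{x,y}$ on $E_2$. By \eqref{eq_pair}, $\zeta-\tau$ is $C$-Lipschitz on each part, and its values at $x$ and $y$ differ by $O(|x-y|)$. This proves the claim.

Taking $E'=E$, we see that $\zeta-\tau$ is a $C$-Lipschitz selection on $E$ of
$$F(x)=\{v: |v|\le C_1,\ v+w^0(x)\in T_x\},$$
where $C_1$ is a large constant independent of $E$. By Theorem \ref{thm_fs}, $F$ has a Lipschitz selection on $X$. Extend it to a Lipschitz map on $\BB$ and add it to $w^0$. The sum is the required field $w$.

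\emph{Step 4: approximation.} Let $\delta$ be small and $L=\log(1/\delta)$. By \eqref{eq_w}, $|w(x)-w(y)|\le CL\max(|x-y|,\delta)$. Fix $x\in X$. We construct stratified fields $W_j$, $0\le j<n$, with
$$\Lip W_j\le CL,\qquad |W_j(x)-w(x)|\le CL\max(\rho_j(x),\delta).$$
As $w$ vanishes on $X^0$, we can take $W_0=0$. If $\rho_{j-1}(x)\le2\max(\rho_j(x),\delta)$, let $W_j=W_{j-1}$. Otherwise $v=(w-W_{j-1})(q_j(x))$ is a tangent vector of length at most $CL\rho_{j-1}(x)$. We then let $W_j=W_{j-1}+V_v$, which agrees with $w$ at $q_j(x)$. The last field $W^x=W_{n-1}$ satisfies $|W^x-w|\le CL\delta$ on $\BB\cap B(x,4\delta)$.

Take a maximal $\delta$-separated set $\{x_i\}$ in $X$. Take $C/\delta$-Lipschitz functions $0\le\chi_i\le1$, vanishing outside $B(x_i,4\delta)$, whose sum is $1$ on $\{\rho\le\delta\}$. Set $w_\delta=w+\sum\chi_i(W^{x_i}-w)$. This field is stratified and within $CL\delta$ of $w$. It is locally $CL$-Lipschitz on $\{\rho>\delta/2\}$, because $w$ is. The same holds on $\{\rho<\delta\}$, where it equals $\sum\chi_iW^{x_i}$. It is thus $CL$-Lipschitz on $\BB$, and we extend it to $\R^n$.
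\end{proof}

In the rest of this section, $0<h\le1$ and $u\in H^1_0(\Omega)$ is a complex valued solution of
\begin{equation}\label{helm}
-h^2\Delta u-u=hf\quad\text{in }\Omega,\qquad f\in L^2(\Omega).
\end{equation}
We put $e(u)=|u|^2+|h\nabla u|^2$ and $\nm u^2=\|u\|^2+\|f\|^2$. Testing \eqref{helm} with $u$ gives $\int e(u)\le3\nm u^2$. Constants do not depend on $h$ or $u$. The next lemma takes care of the scales smaller than $h$.

\begin{lem}\label{lem_log}
We have $\int\log(1+h/\rho)\,e(u)\le C\nm u^2$.
\end{lem}
\begin{proof}
Let $Z$ be contained in a finite union of Lipschitz graphs of positive codimension. In a ball of radius $r$, the points within $\ep r$ of $Z$ have relative measure $O(\ep)$. Hence all the moments of $\log(2+r/\dist(\cdot,Z))$ on such a ball are bounded. The H\"older and Sobolev inequalities on balls of radius $h$ then give
\begin{equation}\label{eq_mass}
\int\log^2\big(2+h/\dist(\cdot,Z)\big)\,|u|^2\le C\nm u^2 .
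\end{equation}
It remains to treat $|h\nabla u|^2$. With $r(x)=\min(h,\rho_{n-2}(x))$ we have
\begin{equation}\label{eq_split}
\log(1+h/\rho)\le\log(1+h/\rho_{n-2})+\log(1+r/\rho).
\end{equation}

For the first term, let $Z\supset X^{n-2}$ be a finite union of Lipschitz graphs over $(n-2)$-dimensional subspaces. Let $F$ be the convolution of $\mathcal H^{n-2}|_Z$ with the fundamental solution of $-\Delta+h^{-2}$. Then $F\geq0$ and $h^2\Delta F\le F$. Since $\mathcal H^{n-2}(Z\cap B(z,s))$ is comparable to $s^{n-2}$ for $z\in Z$, the function $1+F$ is comparable to $\log(2+h/\dist(\cdot,Z))$. Let $F_\ep$ be a mollification of $F$. Testing \eqref{helm} with $F_\ep u$ gives
$$\int F_\ep|h\nabla u|^2=\operatorname{Re}\int F_\ep(u+hf)\bar u+\frac{h^2}2\int|u|^2\Delta F_\ep\le\int F_\ep\,(2|u|+|f|)\,|u| .$$
We let $\ep\to0$, noting that $F_\ep\to F$ in $L^p(\BB)$ for all finite $p$. By Fatou's lemma and \eqref{eq_mass}, $\int F|h\nabla u|^2\le C\nm u^2$.

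For the second term, cover $\BB\setminus X^{n-2}$ by balls $B=B(x,cr(x))$, with $c$ small, whose doubles have bounded overlap. By H\"older's inequality and the moment bound above, it suffices to find $p>2$ such that
\begin{equation}\label{eq_meyers}
\big(\av_B|\nabla u|^p\big)^{2/p}\le C\av_{2B}\big(|\nabla u|^2+r(x)^2|g|^2\big),\qquad g=h^{-2}(u+hf).
\end{equation}
Using the Newtonian potential of $1_{2B}\,g$, write $g=\dv H$ on $2B$, where $(\av_{2B}|H|^{p_0})^{2/p_0}\le Cr(x)^2\av_{2B}|g|^2$ for some $p_0>2$. We claim that every ball $B'$ with $4B'\subset2B$ satisfies
$$\av_{B'}|\nabla u|^2\le C\big(\av_{4B'}|\nabla u|^{m}\big)^{2/m}+C\av_{4B'}|H|^2,\qquad m=\frac{2n}{n+2}.$$
If $2B'$ misses $\pa\Omega$, this follows from the Caccioppoli and Sobolev--Poincar\'e inequalities, applied to $u$ minus its mean. Otherwise let $s$ be the radius of $B'$ and take $q\in2B'\cap\pa\Omega$. Then $q\in S^{n-1}$, and its stratum lies in $\pa\Omega$. Consider the cylinder in $4B'$ centered at $q$, with axis $T_q^\perp$, radius $s$ and height $2s$. By Lemma \ref{lem_flat}(3), each of its segments parallel to the axis meets $\pa\Omega$. Integrating along these segments bounds the mean of $|u|$ on the cylinder by $Cs\av_{4B'}|\nabla u|$. The same two inequalities thus apply to $u$ itself, which proves the claim. Gehring's lemma \cite[Chapter V]{gi} now gives \eqref{eq_meyers}.
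\end{proof}

\begin{pro}[Morawetz inequality]\label{pro_mor}
Every solution of \eqref{helm} satisfies
$$\sum_{j=0}^{n-1}\int_\Omega\log\frac{\rho_{j-1}}{\rho_j}\;|N_j\,h\nabla u|^2\le C\nm u^2 .$$
\end{pro}
\begin{proof}
Let $V$ be a Lipschitz field with flow $\Phi_t$, and write $D\Phi_{-t}=I-tB_t$. As $t\to0$, the matrices $B_t$ stay bounded and tend to $DV$ in the weak-$*$ sense. We have $\det D\Phi_{-t}=1-t\tr B_t+O(t^2)$, and a change of variables gives, for $a,b\in H^1(\R^n)$,
\begin{equation}\label{eq_change}
\int\nabla(a\circ\Phi_t)\cdot\nabla(\bar b\circ\Phi_t)=\int\big(I+t(B_t+B_t^T-\tr B_t)+O(t^2)\big)\nabla a\cdot\nabla\bar b .
\end{equation}
The function $u$ minimizes $v\mapsto\int|h\nabla v|^2-2\operatorname{Re}\int(u+hf)\bar v$ on $H^1_0(\Omega)$. If $\Phi_t$ preserves $\Omega$, we can take $v=u\circ\Phi_t$ and differentiate at $t=0$. This gives
\begin{equation}\label{eq_virial}
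2\operatorname{Re}\int DV\,h\nabla u\cdot h\nabla\bar u=\int\dv V\,\big(|h\nabla u|^2-|u|^2\big)+2\operatorname{Re}\int f\,V\cdot h\nabla\bar u .
\end{equation}
For later use, note that if we only have $\Phi_t(\Omega)\subset\Omega$ for $t\ge0$, then $u\circ\Phi_t$ is admissible for $t\le0$, and \eqref{eq_virial} holds with $\le$.

Apply \eqref{eq_virial} to $w_\delta$. We have $|Dw_\delta|\le C\log(2/\rho)$ uniformly in $\delta$, and $\log(2/\rho)e(u)$ is integrable by Lemma \ref{lem_log}. By dominated convergence, \eqref{eq_virial} holds for $V=w$. Now $Dw=\Lambda(\cdot,0)+O(1)$, and
$$\tr\Lambda(\cdot,0)=\sum_{j=0}^{n-1}(n-j)\log\frac{\rho_{j-1}}{\rho_j}=\sum_{j=0}^{n-1}\log\frac1{\rho_j}.$$
It therefore remains to bound $\int\log(1/\rho_j)(|h\nabla u|^2-|u|^2)$. Write $\log(1/\rho_j)=\psi+\log(1+h/\rho_j)$, with $\psi=-\log(\rho_j+h)$. Lemma \ref{lem_log} handles the second term. For the first, testing \eqref{helm} with $\psi u$ gives
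\begin{equation}\label{eq_lag}
\int\psi\big(|h\nabla u|^2-|u|^2\big)=\int h\psi f\bar u-\int\bar u\;h\nabla\psi\cdot h\nabla u .
\end{equation}
This is $O(\nm u^2)$, since $h\psi$ and $h\nabla\psi$ are bounded.
\end{proof}

A first consequence is that no energy stays within a few wavelengths of $X$.

\begin{lem}\label{lem_nc}
For all $M\ge1$ and $\ep>0$, we have $\int_{\{\rho<Mh\}}e(u)\le\ep\nm u^2$ as soon as $h<h_0(M,\ep)$.
\end{lem}
\begin{proof}
By Caccioppoli's inequality, $\int_{\{\rho<Mh\}}e(u)\le C\int_{\{\rho<(M+1)h\}}|u|^2+Ch^2\|f\|^2$, so we need only consider $|u|^2$. It suffices to find, for each $j$, $M$ and $\ep$, a number $M'$ such that
$$\int_A|u|^2\le\ep\nm u^2,\qquad A=\{x\in\Omega:\rho_j<Mh,\ \rho_{j-1}\ge M'h\}.$$
Indeed, we then apply this for $j=n-1$, next for $j=n-2$ with $M'$ in place of $M$, and so on. The last set $\{\rho_{-1}<M'h\}$ is empty for small $h$.

Let $R\ge2M$, and let $M'$ be much larger than $R^2$. Cover $A$ by balls $B=B(q,Rh)$ whose doubles have bounded overlap, with $q\in S^j$ and $\rho_{j-1}(q)\ge M'h/2$. By Lemma \ref{lem_flat}(2) and (3), $X^j\cap4B$ lies within $h$ of a bounded number of planes parallel to $T_q$. Let $v$ be a unit vector orthogonal to $T_q$. A line parallel to $v$ which meets $B$ cuts $2B$ along a segment $J$ of length comparable to $Rh$, and $A\cap J$ has length at most $CMh$. Since $\sup_J|u|^2\le C\int_J\big((Rh)^{-1}|u|^2+Rh\,|v\cdot\nabla u|^2\big)$, we get
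$$\int_{A\cap B}|u|^2\le\frac{CM}R\int_{2B}|u|^2+CMR\int_{2B}|v\cdot h\nabla u|^2 .$$
On $2B$ we have $\rho_{j-1}/\rho_j\ge M'/(8R)$, and $|v\cdot\nabla u|\le|N_j\nabla u|+C(R/M')|\nabla u|$ by Lemma \ref{lem_flat}(2). Summing over $B$ and using Proposition \ref{pro_mor}, we find
$$\int_A|u|^2\le C\Big(\frac MR+\frac{MR}{\log(M'/(8R))}+\frac{MR^3}{M'^2}\Big)\nm u^2 .$$
We choose $R$ large, and then $M'$ large.
\end{proof}

\section{Observability inequality}\label{sec_obs}
Let $\phi_k$ be solutions of \eqref{wave} with $E(\phi_k)=1$, whose initial data tend weakly to $0$. Let $A$ be the square root of the Dirichlet Laplacian, which has discrete spectrum. Put $U_k=\pa_t\phi_k-iA\phi_k$, so that $U_k(t)=e^{-itA}U_k(0)$ and $\|U_k(t)\|=1$. After removing a part whose norm tends to $0$, we may assume that $U_k$ has spectrum in $[2\lambda_k,\infty)$, where $\lambda_k\to\infty$.

For real $\theta\in C_c^\infty(\R)$ and $h=1/\lambda$, set
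$$u^\theta(\lambda,x)=\frac1{\sqrt{2\pi}}\int\theta(t)e^{i\lambda t}U_k(t,x)\,dt,\qquad f^\theta=-2iu^{\theta'}-hu^{\theta''},$$
where the index $k$ is omitted. Since $(\lambda-A)u^\theta=iu^{\theta'}$, the pair $(u^\theta,f^\theta)$ solves \eqref{helm} for each $\lambda\ge1$. The $L^2$ norm of $u^\theta$ over $\{\lambda<\lambda_k\}$ tends to $0$, because the Fourier transform of $\theta$ decays rapidly. We write $\iint$ for the integral in $d\lambda\,dx$ over $\{\lambda\ge\lambda_k\}$, a set on which $h\to0$ uniformly. By Plancherel's theorem, $\int_{\lambda_k}^\infty\nm{u^\theta}^2d\lambda$ is bounded. The estimates of Section \ref{sec_mor} can thus be integrated in $\lambda$. Finally, let $D=-i\nabla$ and
$$Q(a,b)=\int h\nabla a\cdot h\nabla\bar b-a\bar b ,$$
so that \eqref{helm} reads $Q(u,b)=h\int f\bar b$ for all $b\in H^1_0(\Omega)$.

The proof of Theorem \ref{thm_prop} requires three lemmas on the defect measure of $U_k$.

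\begin{lem}\label{lem_mu}
After passing to a subsequence, there is a measure $\mu=\mu_t\,dt$, each $\mu_t$ being a probability measure on $\{(x,\xi):x\in\Ob,\ |\xi|=1\}$, with the following property. Let $V\in\V$, let $\Psi$ be its flow at time $-h$, let $\chi\in C_c(\R^n)$, and let $a,b\in\{1,\xi_1,\dots,\xi_n\}$. Then
\begin{equation}\label{eq_mu}
\iint\chi\;a(hD)u^{\theta_1}\;\overline{(b(hD)u^{\theta_2})\circ\Psi}\longrightarrow\int\theta_1\theta_2\,\chi\,a\,b\;e^{iV(x)\cdot\xi}\,d\mu .
\end{equation}
\end{lem}
\begin{proof}
Let $u$ solve \eqref{helm}, let $v\in H^1(\R^n)$, and put $\psi=\min(1,\dist(\cdot,\R^n\setminus\Omega)/h)$. As $\psi v\in H^1_0(\Omega)$, we have $Q(u,v)=h\int f\psi\bar v+Q(u,(1-\psi)v)$. By Lemma \ref{lem_nc},
$$|Q(u,v)|\le\ep(h)\,\nm u\,\Big(\int e(v)\Big)^{1/2},\qquad\text{with }\ep(h)\to0\text{ as }h\to0.$$
Let $\kappa\in C_c^\infty(\R^n)$ be equal to $1$ near the unit sphere. Taking Fourier transforms in $x$, we deduce that
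\begin{equation}\label{eq_kappa}
\iint e\big(u^\theta-\kappa(hD)u^\theta\big)\to0 .
\end{equation}

Let $\mu$ be the microlocal defect measure, or H-measure, of a subsequence of $U_k$ on $\R^{1+n}$ \cite{ge,ta}. By \eqref{eq_kappa} it is carried by the directions of the plane waves $e^{i\lambda(\xi\cdot x-t)}$ with $\lambda>0$ and $|\xi|=1$, which we parametrize by $\xi$. Its $(t,x)$-marginal is the limit of $|U_k|^2dt\,dx$, so that $\mu=\mu_t\,dt$ as stated. For $b_0\in C_c(\R^n)$, the operator $1_{\lambda>0}\,b_0(hD)$ is a space-time Fourier multiplier of degree $0$. Hence the definition of $\mu$ and \eqref{eq_kappa} give \eqref{eq_mu} when $V$ is replaced by a constant $V_0$, and $\Psi$ by the translation by $-hV_0$.

In the general case, a partition of unity allows us to assume that $|V-V_0|\le\ep$ on the support of $\chi$. By \eqref{eq_kappa} we can replace $b(hD)u^{\theta_2}$ by $v=\kappa(hD)b(hD)u^{\theta_2}$. For small $h$, the convex combinations of $\Psi$ and the translation are uniformly bi-Lipschitz. Therefore $\|\chi\,(v\circ\Psi-v(\cdot-hV_0))\|$ is at most $C(\ep+h)$ times the norm of $h\nabla v$ on the $Ch$-neighborhood of the support of $\chi$. We sum over a partition of bounded overlap and let $\ep\to0$.
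\end{proof}

For $V\in\V$ we put $\beta_V(x,\xi)=\xi\cdot V'(x;\xi)$, which is linear in $V$. We also put $\V_x=\{V(x):V\in\V\}$.

\begin{lem}\label{lem_transport}
We have $\xi\in\V_x$ almost everywhere for $\mu$. Moreover, for $V\in\V$, $\chi\in C_c^\infty(\R^n)$ and real $\theta\in C_c^\infty(\R)$,
\begin{equation}\label{eq_transport}
\int\Big((\theta^2)'\chi+\theta^2\big(\xi\cdot\nabla\chi+i\chi\beta_V\big)\Big)e^{iV(x)\cdot\xi}\,d\mu=0 .
\end{equation}
\end{lem}
\begin{proof}
Write $u=u^\theta$ and $f=f^\theta$, and fix $\ep>0$. The constants $C$ below do not depend on $\ep$.

\emph{Step 1: replacing $DV$ by a continuous matrix.} Take a Whitney stratification of the graph of $V|_\BB$, compatible with the graph of $V|_{\pa\Omega}$. Since $V$ is Lipschitz, it projects to a stratification of $\BB$, and $V$ is analytic on each stratum. Let $X$ be the union of the strata of dimension less than $n$, and refine its stratification by Theorem \ref{thm_strat}. Put $S^n=\BB\setminus X$. By Whitney's condition (a),
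\begin{equation}\label{eq_a}
DV(x)v\to V'(x_0;v)\qquad\text{as }x\to x_0,\ x\in S^n,\quad\text{for }v\in T_{x_0}.
\end{equation}

Let $m$ be the $x$-marginal of $\theta^2\mu$. By \eqref{eq_mu}, the measures $(\int e(u)\,d\lambda)\,dx$ tend weakly to $2m$. Choose compact sets $K_j\subset S^j\cap\Ob$, $0\le j\le n$, whose union $K$ satisfies $m(\Ob\setminus K)\le\ep^2$. The linear maps $P_x$ and $V'(x;P_x\,\cdot)$ depend continuously on $x\in K$. Extend them to continuous matrix functions $\tilde P$ and $\tilde B$ on $\R^n$, bounded by $C$.

Consider the $\delta$-neighborhood of $K_j$, and let $\delta\to0$. On this set $DV\tilde P-\tilde B\to0$ uniformly, by \eqref{eq_a}. If $j=n$, then $I-\tilde P\to0$. If $j<n$, then $I-\tilde P-N_j\to0$ and $\rho_{j-1}/\rho_j\to\infty$, uniformly. We use Proposition \ref{pro_mor} on these neighborhoods, and the choice of $K$ outside them. This gives
\begin{equation}\label{eq_tang}
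\limsup_k\iint|(I-\tilde P)h\nabla u|^2+|(DV-\tilde B)h\nabla u|^2\le C\ep^2 .
\end{equation}
By \eqref{eq_mu}, it follows that $\int\theta^2|(I-P_x)\xi|^2d\mu\le C\ep^2$. As $\ep$ and $\theta$ are arbitrary, $\xi\in T_x$ almost everywhere. The first assertion now follows from Lemma \ref{lem_flat}(4), since $\V_x=\R^n$ for $x\in\Omega$. We also see that $\beta_V=\xi\cdot\tilde B\xi$ almost everywhere over $K$.

\emph{Step 2: a commutator identity.} Let $\Psi$ be as in Lemma \ref{lem_mu}. Put $\tilde u=u\circ\Psi$, $D\Psi=I-hB$ and $\mathcal L=h\nabla u\cdot h\nabla\bar{\tilde u}-u\bar{\tilde u}$. We compute
$$h^{-1}\big(Q((\chi u)\circ\Psi^{-1},u)-Q(u,\bar\chi\tilde u)\big)$$
in two ways. On the one hand we use \eqref{helm}, both test functions being in $H^1_0(\Omega)$. On the other hand we subtract and add $Q(\chi u,\tilde u)$, and use \eqref{eq_change}. Up to an error $O(h)\nm u^2$, the result is
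\begin{multline}\label{eq_comm}
\int\chi\big(u\,\overline{f\circ\Psi}-f\bar{\tilde u}\big)=\int\nabla\chi\cdot\big(u\,h\nabla\bar{\tilde u}-\bar{\tilde u}\,h\nabla u\big)\\
+\int\chi\,(B+B^T)h\nabla u\cdot h\nabla\bar{\tilde u}-\int\chi\,(\tr B)\,\mathcal L .
\end{multline}
We integrate this in $\lambda$, noting that $h\nabla\tilde u=(I+O(h))(h\nabla u)\circ\Psi$. By \eqref{eq_mu}, the left-hand side tends to $2i\int(\theta^2)'\chi e^{iV\cdot\xi}d\mu$. The first term on the right tends to $-2i\int\theta^2\,\xi\cdot\nabla\chi\,e^{iV\cdot\xi}d\mu$.

\emph{Step 3: the last two terms.} As $DV$ is bounded and subanalytic, we can cut $S^n$ into finitely many subanalytic pieces on which its oscillation is at most $\ep$. Let $Y$ be the union of $X$ and the boundaries of these pieces. It is compact, subanalytic, and has empty interior. On $\Omega\setminus Y$, the matrix $DV$ is within $\ep$ of a locally constant matrix $B^\ep$. Fix $M>1+\sup|V|$. Lemma \ref{lem_nc}, applied to a stratification of $Y$, shows that the set $\{\dist(\cdot,Y)<Mh\}$ contributes $o(1)$ to $\iint e(u)+e(\tilde u)$. At points $x\in\Omega$ outside this set, the trajectory from $x$ to $\Psi(x)$ avoids $Y$. There the matrices $B$, $B^\ep$, $DV$ and $DV\circ\Psi$ differ by $O(\ep+h)$.

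Together with \eqref{eq_tang}, this allows us to replace $B\,h\nabla u$ by $\tilde B\,h\nabla u$, and $B\,h\nabla\tilde u$ by $\tilde B\,h\nabla\tilde u$, with errors $O(\ep)+o(1)$ in $L^2(d\lambda\,dx)$. By \eqref{eq_mu} and Step 1, the second term on the right of \eqref{eq_comm} thus contributes $2\int\theta^2\chi\beta_Ve^{iV\cdot\xi}d\mu+O(\ep)+o(1)$.

In the last term we can replace $\chi\tr B$, with the same error, by
$$g=\chi\,(\tr B^\ep)\min(1,\dist(\cdot,Y)/h).$$
This function is Lipschitz. Testing \eqref{helm} with $\bar g\tilde u$ gives
$$\int g\mathcal L=h\int fg\bar{\tilde u}-\int\bar{\tilde u}\,h\nabla g\cdot h\nabla u .$$
Here $h\nabla g$ is bounded, and it is $O(h)$ where $\dist(\cdot,Y)>h$. Hence $\iint g\mathcal L\to0$. Letting $\ep\to0$, we obtain \eqref{eq_transport}.
\end{proof}

The third lemma concerns only the regular part of the boundary, where it is classical (see \cite{gl,bg}). We include a local proof.

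\begin{lem}\label{lem_diff}
For $\mu$-almost every $(t,x,\xi)$, the pair $(x,\xi)$ is not diffractive.
\end{lem}
\begin{proof}
Near a diffractive pair $(x_0,\xi_0)$ with $|\xi_0|=1$, take normal coordinates $(y,z)$, where $z$ is the signed distance to $\pa\Omega$. In the dual coordinates $(\eta,\zeta)$ we have $|\xi|^2=\zeta^2+R(y,z,\eta)$. Let $a(y,z,\eta)$ be a smooth real cut-off, equal to $1$ near our point, with support so small that $D^2z\,\xi\cdot\xi\ge c>0$ when $a\ne0$ and $|\xi|=1$. Put $s=z+1-R$, which equals $z+\zeta^2$ on the support of $\mu$. Let $a_\delta=a\,\psi(s/\delta)$, where $\psi\in C_c^\infty(-1,1)$ is real and $\psi(0)=1$. Since $\{|\xi|^2,s\}=2\zeta(1-\pa_zR)$, we have
$$|\{|\xi|^2,a_\delta\}|\le C(1+|\zeta|/\delta)\,1_{s<\delta}\quad\text{on the support of }\mu.$$

Let $v=a_\delta(y,z,hD_y)u^\theta$, with the usual cut-off to the chart. Then $v\in H^1_0(\Omega)$, and $v$ solves \eqref{helm} with $f$ replaced by
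$$a_\delta(y,z,hD_y)f^\theta-i\operatorname{Op}_h(\{|\xi|^2,a_\delta\})u^\theta+O_{L^2}(h\nm{u^\theta}).$$
Apply the inequality form of \eqref{eq_virial} to $v$, with $V$ equal to $\nabla z$ times a nonnegative cut-off which is $1$ on the support of $v$. The term containing $\dv V$ is $O(h)\nm{v}^2$, by \eqref{eq_lag}. Integrate in $\lambda$ and let $k\to\infty$, with $\delta$ fixed. By \eqref{eq_kappa}, the limits are computed by $\mu$, and we get
$$c\int\theta^2a_\delta^2\,d\mu\le C\int_{\operatorname{supp}a\,\cap\{z+\zeta^2<\delta\}}(\theta^2+\theta'^2)\Big(|\zeta|+\frac{\zeta^2}\delta\Big)d\mu .$$
As $\delta\to0$ the right-hand side tends to $0$, by dominated convergence. Thus $a^2\mu$ gives no mass to $\{z=\zeta=0\}$.
\end{proof}

We can now state and prove the main results.

\begin{thm}\label{thm_prop}
Let $\Omega\subset\R^n$ be a bounded subanalytic open set and let $T>0$. Let $\phi_k$ be solutions of \eqref{wave} of energy $1$ whose initial data tend weakly to $0$. Then there is a probability measure $\Pi$ on $C([0,T];\Ob)$, almost every curve of which is a ray, such that along a subsequence
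$$\int_0^T\!\!\int_\Omega\chi\,\big(|\pa_t\phi_k|^2+|\nabla\phi_k|^2\big)\,dx\,dt\longrightarrow\int\!\!\int_0^T\chi(t,\gamma(t))\,dt\,d\Pi(\gamma)$$
for every $\chi\in C([0,T]\times\Ob)$. The same holds with $2|\pa_t\phi_k|^2$ in place of the energy density.
\end{thm}
\begin{proof}
We have $2|\pa_t\phi_k|^2=|U_k|^2+\operatorname{Re}U_k^2$. The last term tends weakly to $0$, because $\int\theta^2U_k^2\,dt=\int u^\theta(\lambda)u^\theta(-\lambda)\,d\lambda$. Testing \eqref{wave} with $\phi_k$ times a smooth function, and using $\|\phi_k\|\to0$, shows that $|\pa_t\phi_k|^2-|\nabla\phi_k|^2$ also tends weakly to $0$ on $\R\times\R^n$. Both densities therefore converge to the $(t,x)$-marginal of $\mu$, which gives no mass to $\{t=0\}$ or $\{t=T\}$.

Let $V_1,V_2,\dots$ be dense in $\V$ for the uniform norm on $\Ob$, so that the $V_i(x)$ span $\V_x$ for every $x\in\Ob$. The continuous map
$$\iota(x,\xi)=(x,p_1,p_2,\dots),\qquad p_i=V_i(x)\cdot\xi,$$
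is injective on the Borel set $\Sigma=\{x\in\Ob,\ |\xi|=1,\ \xi\in\V_x\}$. By Lemma \ref{lem_transport}, $\Sigma$ carries $\mu_t$ for almost every $t$. Define a Borel vector field $b$ on $\R^{\mathbb N}$ by $b\circ\iota=(\xi,\beta_{V_1},\beta_{V_2},\dots)$ on $\Sigma$, and $b=0$ outside $\iota(\Sigma)$. Each of its components is bounded.

Apply \eqref{eq_transport} to the finite sums $V=\sum s_iV_i$, and use Fourier inversion in $s$. Since the functions $\theta^2$ span $C_c^\infty(\R)$, the measures $\nu_t=\iota_*\mu_t$ satisfy $\pa_t\nu_t+\dv(b\,\nu_t)=0$ against smooth functions of finitely many coordinates. They are carried by a fixed compact set, so they have a weakly continuous version. The superposition principle \cite[Theorem 7.1]{at} states that such a solution is the family of time marginals of a probability measure on the integral curves $(\gamma,p_1,p_2,\dots)$ of $b$, each coordinate of which is absolutely continuous. Let $\Pi$ be the law of $\gamma$. The convergence statement then holds, and it remains to see that almost every $\gamma$ is a ray.

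Almost every curve lies in $\iota(\Sigma)$ for almost all $t$. By Lemma \ref{lem_diff}, it thus satisfies (i) and (iii) of Definition \ref{dfn_ray}. Moreover, on a set $G$ of times of full measure,
$$p_i=V_i(\gamma)\cdot\gamma'\quad\text{and}\quad p_i'=\beta_{V_i}(\gamma,\gamma')\qquad\text{for all }i.$$
Take any $V\in\V$. The function $g=V(\gamma)\cdot\gamma'$ is a uniform limit on $G$ of functions $p_i$, so it extends continuously to $[0,T]$. Given $t_0\in[0,T]$, choose a finite sum $W=\sum s_iV_i$ which agrees with $V$ at $\gamma(t_0)$. Then
\begin{equation}\label{eq_g}
g(t)-\sum s_ip_i(t)=(V-W)(\gamma(t))\cdot\gamma'(t)=O(|t-t_0|),\qquad t\in G.
\end{equation}
Hence $g$ has bounded difference quotients at each point $t_0$. It is therefore differentiable almost everywhere, and it maps null sets to null sets. Suppose that $t_0\in G$ is a point where $g$ is differentiable and $\gamma'$ is approximately continuous. Then \eqref{eq_g} gives $g'(t_0)=(\beta_W+\beta_{V-W})(\gamma,\gamma')=\beta_V(\gamma,\gamma')$. As $g'$ is bounded and the image by $g$ of an interval $J$ has measure at most $\int_J|g'|$, the function $g$ is Lipschitz. Finally $\beta_V(\gamma,\gamma')=\gamma'\cdot(V\circ\gamma)'$ almost everywhere, which proves (ii).
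\end{proof}

\begin{thm}\label{thm_obs}
Let $\Omega\subset\R^n$ be a bounded connected subanalytic open set, and let $\omega$ be a nonempty relatively open subset of $\Ob$. Assume that every ray of length $T_0>0$ meets $\omega$. Then for each $T>T_0$ there is a constant $C$ such that every solution of \eqref{wave} satisfies
$$E(\phi)\le C\int_0^T\!\!\int_\omega|\pa_t\phi|^2\,dx\,dt .$$
\end{thm}
\begin{proof}
We follow the compactness and uniqueness argument of \cite{blr}. Every ray of length $T_0$ spends a positive time in $\omega$. By Theorem \ref{thm_prop}, every sequence of solutions of energy $1$ which tends weakly to $0$ therefore satisfies
\begin{equation}\label{eq_high}
\liminf_k\int_0^{T_0}\!\!\int_\omega|\pa_t\phi_k|^2>0 .
\end{equation}

For $s\ge T_0$, let $\mathcal N_s$ be the space of solutions such that $\pa_t\phi=0$ on $(0,s)\times\omega$. By \eqref{eq_high} it contains no infinite orthonormal sequence, so it has finite dimension. As it decreases with $s$, we have $\mathcal N_s=\mathcal N_{s'}$ for some $T_0\le s<s'\le T$. This space is then invariant under small positive time translations, and hence under all of them. If it were not zero, its complexification would contain a solution $e^{i\lambda t}\psi(x)$, where $\psi$ is a Dirichlet eigenfunction vanishing on $\omega\cap\Omega$. This is impossible, since $\psi$ is analytic and $\Omega$ is connected. Thus $\mathcal N_T=0$.

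If the inequality failed, there would be solutions $\phi_k$ of energy $1$ such that $\int_0^T\!\int_\omega|\pa_t\phi_k|^2\to0$. Every weak limit of this sequence lies in $\mathcal N_T$. The sequence thus tends weakly to $0$, which contradicts \eqref{eq_high}.
\end{proof}

\begin{rem}
By \cite{li,ha}, the hypothesis of Theorem \ref{thm_obs} gives exact controllability in $H^1_0\times L^2$ with controls in $L^2((0,T)\times\omega)$. It also gives exponential decay of the energy for $\pa_t^2\phi-\Delta\phi+a\,\pa_t\phi=0$, whenever $a\ge0$ is bounded and $\inf_\omega a>0$. The hypothesis bears on all rays, including those diffracted by the singularities, and we do not claim that it is necessary.
\end{rem}

\end{document}
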